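# Homotopy types of closed $\mathfrak g$-manifolds with invariant volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a free, volume preserving action of a Lie algebra on a closed manifold imposes no condition on any finite part of the homotopy type. Given a linear Lie group $G$, a finite complex $X$ and an integer $k$, we construct a closed real analytic manifold with a $k$-connected map to $X$ on which $G$ acts analytically, locally freely and preserving a volume. The action is mixing if $G$ is not compact, and the stable tangent bundle may be prescribed. In particular, simple Lie groups of higher rank have such actions on closed manifolds of arbitrarily high connectivity. So the fundamental group conjecture of the Zimmer program fails, and it cannot be repaired by using homotopy or homology groups in a bounded range of degrees.

**Table of contents**

1. Introduction
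2. A stable family of homogeneous $\mathfrak g$-manifolds
3. Equivariant tubular neighborhoods
4. Surgery with invariant volume
5. Marked manifolds
6. Realization of homotopy types

## 1. Introduction

Following Alekseevsky and Michor [1], a *$\mathfrak g$-manifold* is a manifold $M$ together with a homomorphism from a finite dimensional real Lie algebra $\mathfrak g$ into its vector fields. The action is *free* if the field of each nonzero element vanishes nowhere. On a closed manifold it then integrates to a locally free action of the simply connected Lie group [14].

In [1] free $\mathfrak g$-manifolds are studied as generalized principal bundles. For a compact structure group, the topology of a closed principal bundle is unrestricted in any fixed range of degrees, because the Stiefel manifolds are closed and arbitrarily highly connected. We ask whether the same is true for noncompact groups, and for actions which preserve a volume.

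For noncompact simple groups $G$ the known results suggest the opposite. If the action is transitive, Cartan's developing [1, 5.2] shows that $\pi_1(M)$ is a lattice. If an analytic action preserves a volume and an analytic rigid geometric structure, then by Gromov [10] the group $\pi_1(M)$ has a linear representation whose Zariski closure locally contains $G$. Zimmer [21] obtained restrictions on $\pi_1(M)$ from dynamical hypotheses instead. One of the basic conjectures of the Zimmer program [6, Conjecture 1.4] says that in real rank at least two an invariant volume alone forces a finite index subgroup of $\pi_1(M)$ to surject onto an arithmetic lattice in a group locally containing $G$. The exotic actions of Katok and Lewis [13], Benveniste [2], Fisher and Whyte [8], and Fisher [7] are made by blowing up and gluing. They change the fundamental group by amalgamations and HNN extensions; see [6] and [3].

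Our principal result is the following. Recall that a map is *$k$-connected* if it is bijective on $\pi_i$ for $i<k$ and surjective on $\pi_k$.

**Theorem.** *Let $G$ be a closed subgroup of $GL(m,\mathbb R)$, let $X$ be a finite connected CW complex with a real vector bundle $E$, and let $k\ge2$. Then there is a closed real analytic manifold $M$, whose dimension depends only on $m$ and $k$, with the following properties.*

1. *$G$ acts on $M$ faithfully, analytically and locally freely, and preserves an analytic volume. The action is mixing if $G$ is not compact.*
2. *There is a $k$-connected map $f:M\to X$ such that $TM$ is stably isomorphic to $f^*E$.*

So the homotopy groups, the cohomology ring and the Pontryagin and Stiefel-Whitney classes of $M$ are arbitrary below degree $k$.

The main difficulty lies in the higher degrees. An equivariant surgery cannot be performed along a sphere, but only along a product such as $Y\times S^b$, where $Y$ is a closed $G$-manifold with large homology. It kills one class and creates a shifted copy of the homology of $Y$. We remove the new classes by surgeries which are equivariant for a smaller group. This works because the fixed set of a lattice in the smaller group carries all low dimensional homology of the manifold, and because the surgery preserves this property. In a range of degrees, each step replaces the homotopy fiber of $f$, homologically, by its join with a connected space.

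In section 2 we introduce compact quotients $Y_n$ of $Sp(n,n)$ and prove that their homology stabilizes. Section 3 provides analytic equivariant tubular neighborhoods in which both the action and the volume are standard. In section 4 we define a surgery which changes a manifold only along a null set. It extends the gluing of [13] and [2] from an interval to an arbitrary compact manifold with boundary. Section 5 contains the inductive step, and the theorem is deduced in section 6.

## 2. A stable family of homogeneous $\mathfrak g$-manifolds

**2.1. Notation.** Groups act from the left, and $\alpha_M$ is the fundamental vector field of $\alpha\in\mathfrak g$. Thus $\alpha\mapsto-\alpha_M$ is an action in the sense of [1]. Analytic means real analytic, and a *volume* is a positive analytic density. Homology has integer coefficients. We use freely that analytic manifolds embed analytically in Euclidean space, so that analytic tubular neighborhoods exist and analytic maps and sections are dense among smooth ones [9].

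Let $F=\mathbb Q(\sqrt5)$, with ring of integers $\mathcal O$. The unit $\varepsilon=(1-\sqrt5)/2$ is negative and has positive conjugate. Let $\mathbb I\subset\mathbb H$ be the ring of icosians, the $\mathbb Z$-span of the binary icosahedral group $\mathbb I^1$. It is a maximal order in a quaternion algebra over $F$ which ramifies exactly at the two real places. Its right ideals are principal, and $\mathbb I^1$ is its group of elements of norm one [17].

On the right $\mathbb H$-module $V_n=\mathbb H^{2n}$ consider the form
$$h(x,y)=\sum_{i=1}^n\big(\bar x_{2i-1}y_{2i-1}+\varepsilon\,\bar x_{2i}y_{2i}\big).$$
Its isometry group $G_n\cong Sp(n,n)$ is connected, simply connected and simple. Let $\Gamma_n$ be the stabilizer of the unimodular hermitian module $L_n=\mathbb I^{2n}$. The conjugate of $h$ is positive definite, so $\Gamma_n$ is a cocompact lattice [15]. We put
$$Y_n=G_n/\Gamma_n=\{gL_n:g\in G_n\}.$$
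By Borel's density theorem [20], finite dimensional $G_n$-modules have the same submodules and the same homomorphisms over $\Gamma_n$ as over $G_n$.

For $j<n$ write $V_n=V_j\oplus V_{n-j}$, and let $G_j\subset G_n$ act on the first summand. Then
$$\mathfrak g_n=\mathfrak g_j\oplus W_j\oplus\mathfrak g_{n-j},\qquad W_j=\operatorname{Hom}_{\mathbb H}(V_{n-j},V_j),$$
is the decomposition into $G_j$-isotypic parts. The last part is trivial.

**2.2. Lemma.**

1. *If $p<n$, the orthogonal complement of an isometric copy of $L_p$ in $L_n$ is isometric to $L_{n-p}$. Hence $\Gamma_n$ is transitive on the isometric embeddings $L_p\to L_n$.*
2. *If $r<n$, the orthogonal complement of any $r$ vectors of $L_n$ contains an isometric copy of $L_1$.*

*Proof.* We use three standard facts.

- Nondegenerate hermitian spaces over $\mathbb I\otimes_{\mathcal O}F$ are classified by their rank and their two signatures [16, Chapter 10].
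- If such a space is indefinite at a real place, the $F$-points of its isometry group are dense in the finite adelic points (strong approximation, [15, Theorem 7.12]).
- For each prime $\mathfrak p$ we have $\mathbb I_{\mathfrak p}\cong M_2(\mathcal O_{\mathfrak p})$, and hermitian $\mathbb I_{\mathfrak p}$-lattices of rank $s$ correspond to alternating $\mathcal O_{\mathfrak p}$-lattices of rank $2s$. So unimodular ones are determined by their rank.

(1) The complement is unimodular. By the first and third facts it lies in the genus of $L_{n-p}$. By the second, this genus has only one class.

(2) Let $N$ be the complement. The space $N\otimes F$ is nondegenerate, since the conjugate form is definite. Its indices at the first real place are both at least $n-r$. So there is an isometric embedding $e:L_1\otimes F\to N\otimes F$.

At a prime $\mathfrak p$, the lattice $N_{\mathfrak p}$ corresponds to the complement of $2r$ vectors in a unimodular alternating lattice of rank $4n$. Every vector of such a lattice lies in a unimodular plane. So the $2r$ vectors lie in a unimodular sublattice of rank at most $4r$, and $N_{\mathfrak p}$ contains a copy of $L_{1,\mathfrak p}$.

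By Witt's theorem there are isometries $g_{\mathfrak p}$ of $N\otimes F_{\mathfrak p}$ with $g_{\mathfrak p}e(L_1)\subset N_{\mathfrak p}$, and we may take $g_{\mathfrak p}=1$ for almost all $\mathfrak p$. This is an open adelic condition, so a global isometry $g$ satisfies it. Then $ge(L_1)\subset N$. ∎

**2.3. Lemma.** *For $j<l$, the fixed set of $\Gamma_j$ in $Y_l$ is $\{L_j\oplus L':L'\in Y_{l-j}\}$. If $g\in G_j$ maps some point of this set into this set, then $g\in\Gamma_j$.*

We identify this fixed set with $Y_{l-j}$.

*Proof.* Let $L\in Y_l$ be fixed, and let $e_1,\dots,e_{2j}$ be the standard basis of $V_j$. For $u\in\mathbb I^1$ let $\delta_i(u)\in\Gamma_j$ multiply the $i$-th coordinate by $u$ from the left. If $u$ has order six, then $u-u^2=1$, so $\delta_i(u)-\delta_i(u)^2$ is the projection onto $e_i\mathbb H$. Hence $L$ is the orthogonal sum of the modules $L\cap e_i\mathbb H$ and of $L'=L\cap V_{l-j}$.

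Each $L\cap e_i\mathbb H$ is projective of rank one, so it equals $e_ia\mathbb I$ for some $a\in\mathbb H$. Invariance under all $\delta_i(u)$ means that $a$ normalizes $\mathbb I^1$. The icosahedral group is its own normalizer in $SO(3)$, so we may take $a$ real.

The summand is unimodular and its conjugate form is positive. Therefore $a^2$ is a totally positive unit of $\mathcal O$. Such a unit is a square, so $a\in\mathcal O^*$ and $L\cap e_i\mathbb H=e_i\mathbb I$. Thus $L=L_j\oplus L'$, and $L'\in Y_{l-j}$ by 2.2.(1). The last assertion follows from $g(L_j\oplus L')=gL_j\oplus L'$. ∎

**2.4. Proposition.** *For each $k$ there is $n_0>k+2$ such that for all $n>n_0$:*

1. *$H_i(Y_n,Y_{n-1})=0$ for $i\le k$.*
2. *$\Gamma_n$ is normally generated by $\Gamma_{n-1}$.*

Stability theorems of this kind are due to Vogtmann [18] over fields and to Collinet [5] over arithmetic rings. We give a short proof by Quillen's method. It uses the common neighbor argument known for clique complexes; see [12].

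*Proof.* Call an isometric embedding $L_1\to L_n$ a *vertex*. Let $C_p$ be the free abelian group on the sequences of $p+1$ pairwise orthogonal vertices, for $p\ge-1$, with the usual boundary $\partial$.

This complex is exact in any given range of degrees if $n$ is large. To see this, we construct a contraction $c$ by induction on $p$, such that the image of a basis element involves a number of vertices bounded in terms of $p$ only. For a basis element $\sigma$, the chain $z=\sigma-c\,\partial\sigma$ is a cycle involving boundedly many vertices. By 2.2.(2) some vertex $v$ is orthogonal to all of them. Put $c\sigma=v*z$. Then $\partial c\sigma=z$, as required.

By 2.2.(1), for $p+1<n$ the group $\Gamma_n$ is transitive on the basis of $C_p$, with stabilizer $\Gamma_{n-p-1}$. So in any given range there is, for large $n$, a spectral sequence
$$E^1_{pq}=H_q(\Gamma_{n-p-1})\Longrightarrow0,\qquad p\ge-1 .$$
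The faces of the standard sequence differ by permutations of the copies of $L_1$, which centralize its stabilizer. So each face induces the stabilization map $s$. Hence $d^1=s$ for even $p$, and $d^1=0$ for odd $p$.

Assume that $s$ is bijective in degrees below $q$ for large $n$. Then the rows of $E^2$ below the $q$-th vanish for $p\le q+1$. So $E^2_{-1,q}=\operatorname{coker}s$ and $E^2_{0,q}=\ker s$ survive, and hence are zero. By induction $H_q(\Gamma_{n-1})\cong H_q(\Gamma_n)$ for each $q$ and large $n$. The same then holds with any trivial coefficients.

The deck group $\Gamma_n$ acts trivially on $H_*(G_n)$, since $G_n$ is connected. The inclusion $G_{n-1}\to G_n$ is $(4n-2)$-connected. Comparing the spectral sequences $H_p(\Gamma_n;H_q(G_n))\Rightarrow H_{p+q}(Y_n)$ gives (1).

Exactness at $C_0$ says that the orthogonality graph is connected, and $\Gamma_n$ is transitive on its oriented edges. So $\Gamma_n$ is generated by $\Gamma_{n-1}$ and the transposition of the first two copies of $L_1$. This transposition is conjugate to one in $\Gamma_{n-1}$, which proves (2). ∎

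## 3. Equivariant tubular neighborhoods

**3.1. Averaging.** In this section and the next, $G=G_l$, $\Gamma=\Gamma_l$ and $Y=Y_l$. Let $M$ be a closed analytic manifold with a locally free analytic $G$-action, and let $D_l=M^\Gamma$. We assume:

1. Each $x\in D_l$ is the center of an analytic chart in which the germs of all elements of $\Gamma$ are linear.
2. If $x\in D_l$ and $gx\in D_l$, then $g\in\Gamma$.

By (1), $D_l$ is an analytic submanifold with $T_xD_l=(T_xM)^\Gamma$. We assume furthermore that $TM|D_l=TD_l\oplus\mathfrak g_M\oplus\mathcal W$, where $\mathfrak g_M$ is tangent to the orbits, and that there is an analytic $\Gamma$-equivariant isomorphism $A:D_l\times W_l\to\mathcal W$.

**Lemma.** *Let $Q$ be a finite dimensional $G$-module, and let $s:M\to Q$ be analytic near $D_l$. Then there is an analytic germ $Rs$ along $D_l$ which is $\Gamma$-equivariant. If the $r$-jet of $s$ at $x\in D_l$ is equivariant, then $Rs$ has the same $r$-jet at $x$.*

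This is the unitary trick, as used by Guillemin and Sternberg [11] and, for lattices, by Cairns and Ghys [4].

*Proof.* The $\Gamma$-module $T_xM$ extends to $G$. So a compact real form $K$ of the complexification of $G$ acts on $T_xM\otimes\mathbb C$. In a linearizing chart extend $s$ holomorphically to a $K$-invariant ball, and put
$$Rs(v)=\int_K g^{-1}s(gv)\,dg .$$
The $r$-jets at $x$ of maps $M\to Q$ form a completely reducible $\Gamma$-module. By Borel density, $R$ induces on it the unique equivariant projection onto the invariants. So $Rs$ is real, equivariant and independent of the chart. The formula commutes with translations along the fixed subspace. Therefore the germs at the different points of $D_l$ fit together. ∎

**3.2. Proposition.** *There is an analytic open embedding $\psi$ of a neighborhood of the zero section of $Y\times D_l\times W_l$ into $M$ with the following properties. It is $\mathfrak g$-equivariant for the action $g(y,x,w)=(gy,x,gw)$. It satisfies $\psi(g\Gamma,x,0)=gx$. Its derivative at $(e\Gamma,x,0)$ along $W_l$ is $A_x$.*

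*Proof.* Apply $R$ to an analytic embedding of $M$ into a Euclidean space with trivial action, and compose with an analytic retraction onto the image of $D_l$. This gives a $\Gamma$-invariant germ of a retraction $p:M\to D_l$.

Next choose an analytic map $s:M\to\mathfrak g\oplus W_l$ near $D_l$ which vanishes on $D_l$, and whose derivative there is inverse to $(\alpha,w)\mapsto\alpha_M+Aw$. Then $(p,Rs)$ is an equivariant germ of a diffeomorphism along $D_l$. Let $\tau$ be the restriction of its inverse to $D_l\times W_l$, and put
$$\psi(g\Gamma,x,w)=g\,\tau(x,g^{-1}w).$$
Here $g$ runs through a compact set whose interior maps onto $Y$. Two representatives in this set differ by one of finitely many elements of $\Gamma$. So $\psi$ is well defined for small $w$, and it is $\mathfrak g$-equivariant. It is a local diffeomorphism along the zero section, and it is injective there by 3.1.(2). Hence it is an embedding nearby. ∎

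**3.3. The volume in a tube.** Let $\mu$ be an invariant volume on $Y$. Let $D$ be a closed analytic manifold, and let $W$ be a $G$-module of dimension $d$ with Lebesgue measure $dw$.

**Lemma.** *Each $\mathfrak g$-invariant volume near the zero section of $Y\times D\times W$ can be brought into the form $\mu\otimes\nu\otimes dw$, with $\nu$ a volume on $D$. This is done by a $\mathfrak g$-equivariant analytic diffeomorphism whose $1$-jet along the zero section is the identity.*

*Proof.* By invariance we can choose $\nu$ such that the volume is $J\cdot\mu\otimes\nu\otimes dw$, with $J=1$ on the zero section. The function
$$P(y,x,w)=d\int_0^1J(y,x,tw)\,t^{d-1}\,dt$$
is analytic and $\mathfrak g$-invariant, and it equals $1$ on the zero section. The map $(y,x,w)\mapsto(y,x,P^{1/d}w)$ is therefore equivariant. Its Jacobian is $P+\frac1d\,\partial_t|_{t=1}P(y,x,tw)$, which equals $J$ by partial integration. ∎

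## 4. Surgery with invariant volume

**4.1. Lemma.** *Let $B$ be a compact connected smooth manifold whose boundary is a nonempty analytic manifold $D$. Let $\nu$ be a volume on $D$ and let $d>0$. Then $B$ embeds as a domain with analytic boundary $D$ in an analytic manifold $\hat B$, which carries a volume $\beta$ and a complete analytic vector field $\xi$ with flow $\mathrm{Fl}_t$ such that:*

1. *$(x,t)\mapsto\mathrm{Fl}_t(x)$ maps $D\times\mathbb R$ diffeomorphically onto the complement of a compact null set $C$, and $B=C\cup\bigcup_{t\le0}\mathrm{Fl}_t(D)$.*
2. *This map pulls $\beta$ back to $e^{d\cdot t}\,\nu\otimes dt$.*

*Proof.* Give $B$ an analytic structure extending that of $D$, and an analytic metric with volume $\beta_0$. Solve $\Delta u=1$ with $u|D=0$. By Hopf's lemma $\operatorname{grad}u$ points outward along $D$. Approximating it, we get an analytic field $v$ which points outward and has positive divergence. Put
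$$\beta=(\operatorname{div}v)\,\beta_0,\qquad \xi=\frac{d}{\operatorname{div}v}\,v .$$
Then $\mathcal L_\xi\beta=d\cdot\beta$. Attach $D\times[0,\infty)$ to $B$ by means of the flow, and extend $\beta$ by this equation. The set $C=\bigcap_{t\le0}\mathrm{Fl}_t(B)$ is null, since $\mathrm{Fl}_t$ multiplies volumes by $e^{d\cdot t}$.

This gives (1), and it gives (2) with some volume $\nu'$ in place of $\nu$. Write $\nu=e^{d\cdot\chi}\nu'$, and move the boundary to the hypersurface $\{\mathrm{Fl}_{\chi(x)}(x):x\in D\}$. ∎

**4.2. The construction.** Let $W$ be a $G$-module of dimension $d\ge2$ with a Euclidean norm, which need not be invariant. Denote its unit sphere by $S$ and its closed unit ball by $\mathbb D$. Let $M$ be a closed connected analytic $G$-manifold with a locally free action and an invariant volume. Assume that
$$\psi:Y\times D\times\{|w|<4\}\to M$$
is a $\mathfrak g$-equivariant analytic open embedding which pulls the volume back to $\mu\otimes\nu\otimes dw$. Let $B$ and $\hat B$ be as in 4.1.

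The group $G$ acts analytically on $Y\times\hat B\times S$ by
$$g(y,x,u)=\Big(gy,\ \mathrm{Fl}_{\log|gu|}(x),\ \frac{gu}{|gu|}\Big).\tag{1}$$
The map
$$(y,x,w)\mapsto\Big(y,\ \mathrm{Fl}_{\log|w|}(x),\ \frac{w}{|w|}\Big)\tag{2}$$
is an equivariant diffeomorphism from $Y\times D\times(W\setminus0)$ onto the complement of the *core* $Y\times C\times S$. By 4.1.(2) it takes $\mu\otimes\nu\otimes dw$ to the product of $\mu$, $\beta$ and the round volume of $S$. By continuity this product is invariant everywhere.

Remove the zero section of the tube from $M$, and glue in the core by means of (2). We get a closed connected analytic manifold
$$M'=M^\circ\cup(Y\times B\times S),\qquad M^\circ=M\setminus\psi(\{|w|<1\}).$$

**Proposition.** *$M'$ carries a locally free analytic $G$-action and an invariant volume. The core is an invariant null set. Its complement is isomorphic to $M\setminus\psi(Y\times D\times0)$ as an analytic $G$-manifold with volume.*

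*Proof.* The $\mathfrak g$-actions and the volumes agree on the overlap. The resulting action integrates, since $M'$ is closed and $G$ is simply connected. Along the core it is given by (1), and it is locally free there because it covers the action on $Y$. ∎

**4.3. The trace.** Let $N$ be the union of $M$ and $Y\times B\times\mathbb D$, glued along $Y\times D\times\mathbb D$. Then $N$ is also obtained from $M'$ by attaching $Y\times B\times\mathbb D$ along $Y\times B\times S$. Hence the pair $(N,M')$ is $(d-1)$-connected.

## 5. Marked manifolds

**5.1. Markings.** Fix $m\ge1$, $k\ge2$, a finite connected complex $X$ with fundamental group $\pi$, and a vector bundle $E$ over $X$. Take $n_0$ from 2.4 and put $n=m+kn_0$. We call the numbers
$$m,\quad m+n_0,\quad\dots,\quad m+(k-1)n_0$$
the *levels*. For a space $Z$ with a map to $X$, let $\tilde Z$ be the pullback of the universal cover $\tilde X$. The relative homology of a map is that of its mapping cylinder.

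A *structure* on a manifold $M$ of dimension $\dim\mathfrak g_n$ consists of a continuous map $f:M\to X$ and a continuous fiberwise isomorphism
$$\Theta:TM\oplus\mathbb R^a\to U\oplus E,\qquad U=\mathfrak g_n\oplus\mathbb R^b,$$
which covers $f$. We may increase $a$ and $b$ simultaneously. The group $G_n$ acts on $\mathfrak g_n$ by the adjoint representation, and trivially on $\mathbb R^a$, $\mathbb R^b$ and $E$.

Let $M$ be a $G_l$-manifold with a structure, and let $j\le l$ be a level. Put $D_j=M^{\Gamma_j}$ and $Z_j=G_j\cdot D_j$. We say that $M$ is *marked at level $j$* if:

1. Each point of $D_j$ is the center of an analytic chart which linearizes $\Gamma_j$.
2. If $g\in G_j$ maps some point of $D_j$ into $D_j$, then $g\in\Gamma_j$.
3. Over $Z_j$, the map $f$ is $G_j$-invariant, $\Theta$ is $G_j$-equivariant, and $\Theta(\alpha_M)=\alpha$ for $\alpha\in\mathfrak g_j$.
4. $H_i(\tilde M,\tilde D_j)=0$ for $i\le k$.

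**Example.** Give $Y_n$ a constant map $f$ and the framing by fundamental vector fields, with $a=\operatorname{rank}E$ and $b=0$. Then $Y_n$ is marked at all levels. Condition (1) holds in exponential charts, (3) is clear, and (2) and (4) follow from 2.3 and 2.4.

**5.2. Proposition.** *Let $l$ be a level. Let $M$ be a closed connected analytic $G_l$-manifold with a locally free action, an invariant volume and a structure, which is marked at all levels $j\le l$. Assume that either $M$ is the example above, or $f$ is bijective on $\pi_1$. Assume also that*
$$H_i(\tilde X,\tilde M)=0\quad\text{for }i\le c,\qquad\text{where }0\le c<k .$$
*Then there is a surgery $M'$ of $M$, as in 4.2, with a structure $(f',\Theta')$ such that:*

1. *$M'$ is marked at all levels $j<l$.*
2. *$f'$ is bijective on $\pi_1$.*
3. *$H_i(\tilde X,\tilde M')=0$ for $i\le c+1$.*

*Proof.* We write $Y=Y_l$. Throughout, $j$ is a level below $l$, so that $l-j\ge n_0$.

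*Step 1. The manifolds $D$ and $B$.* Over $D_l$, the map $\Theta$ respects the isotypic decomposition under $\Gamma_l$. It maps the tangent spaces of the orbits onto $\mathfrak g_l$, an analytic subbundle $\mathcal W$ onto $W_l$, and $TD_l\oplus\mathbb R^a$ onto $U^{G_l}\oplus E$. In particular $\dim D_l=\dim\mathfrak g_{n-l}>2k+2$. By 5.1.(4), $D_l$ is connected.

Let $B_0\subset D_l$ be the union of the handles of index at most $k$ in a handle decomposition, chosen with analytic boundary $D$. The inclusions $D\to B_0\to D_l$ are $k$-connected. Hence $D$ is connected and
$$H_i(\tilde M,\tilde D)=0\quad\text{for }i\le k.\tag{4}$$

We now use ordinary surgery below the middle dimension [19, Theorem 1.2]. It says that a map from a compact manifold of dimension at least $2k$ to a finite complex, covered by a stable bundle map, can be made $k$-connected by surgeries in the interior which retain the bundle map. Applied to $B_0$, it gives a compact manifold $B$ with boundary $D$, a $k$-connected map $f_B:B\to X$, and a fiberwise isomorphism
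$$\Theta_B:TB\oplus\mathbb R^a\to U^{G_l}\oplus E$$
over $f_B$. These agree with $f$ and $\Theta$ along $D$.

*Step 2. The tube.* Choose an analytic equivariant isomorphism $A:D_l\times W_l\to\mathcal W$ such that $\Theta\circ A$ is close to the identity. Apply 3.2, and identify a neighborhood of $D$ in $D_l$ analytically with a neighborhood of $D\times0$ in $D\times\mathbb R$. Then apply 3.3. We obtain a tube $\psi$ as in 4.2, with $W=W_l\oplus\mathbb R$.

As norm on $W$ we take a large multiple of the standard one; enlarging the multiple shrinks the tube. Both $W^{G_j}$ and its orthogonal complement are $G_j$-invariant, and $\dim W^{G_j}>k+2$. Let $\rho$ be the outward unit vector of the summand $\mathbb R$, and let $\eta$ be the corresponding normal field of $D$ in $D_l$.

Since $\psi$ is $\mathfrak g_l$-equivariant, it commutes with any given compact subset of $G_l$ on a sufficiently small tube. Now $\Gamma_j$ is finitely generated and cocompact in $G_j$. So for a small tube, 2.3 gives
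$$\psi^{-1}(D_j)=Y_{l-j}\times D\times W^{G_j},\qquad \psi^{-1}(Z_j)=(G_j\cdot Y_{l-j})\times D\times W^{G_j},\tag{5}$$
both restricted to $|w|<4$. Let $M'$ be the result of the surgery 4.2.

*Step 3. The new structure.* Call a deformation of a structure *admissible* if it retains 5.1.(3) at all levels $j<l$.

Identify the tangent spaces of the tube with $\mathfrak g_l\oplus TD\oplus W$. On the second set in (5), the group $G_j$ fixes $w$, and it acts on these tangent spaces by $\operatorname{Ad}\oplus\operatorname{id}\oplus\,g$. The fundamental field of $\alpha\in\mathfrak g_j$ is $(\alpha,0,0)$ there. So composing $(f,\Theta)$ with a radial deformation $w\mapsto\lambda(|w|)w$ is admissible, and we may assume that $(f,\Theta)$ is independent of $w$ for $|w|\le3$.

By 5.1.(3) at level $l$, it is then also independent of $y$. It is the identity on $\mathfrak g_l$, it is $\Theta_B$ on $TD\oplus\mathbb R\rho\oplus\mathbb R^a$ with $\rho$ read as $\eta$, and it is $\Theta\circ A$ on $W_l$. The last map commutes with $G_l$ and is close to the identity. By a linear interpolation, which is admissible, we make it the identity for $|w|\le2$.

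Now add a summand $\mathbb R\kappa$ to $\mathbb R^a$ and a summand $\mathbb R\rho$ to $U$, with $\Theta(\kappa)=\rho$. The target becomes $\mathfrak g_l\oplus(U^{G_l}\oplus E)\oplus W$. On $Y\times B\times S$ define $f'(y,x,u)=f_B(x)$. Define $\Theta'$ there as the sum of the identity of $\mathfrak g_l$, of $\Theta_B$, and of the map $T_uS\oplus\mathbb R\kappa\to W$ which sends $\kappa$ to $u$. After a homotopy of $\Theta_B$, we may identify the outward field $\xi$ along $D$ with $\eta$.

It remains to match $\Theta$ and $\Theta'$ along $|w|=1$. For $u\in S$ let
$$R_{u,\theta}:W\oplus\mathbb R\kappa\to\mathbb R\eta\oplus W$$
be the identity on $u^\perp$, with
$$u\mapsto\cos\theta\,\eta+\sin\theta\,u,\qquad \kappa\mapsto\cos\theta\,u-\sin\theta\,\eta .$$
At a point $(y,x,u)$ both structures have the form
$$\operatorname{id}_{\mathfrak g_l}\oplus\big((\Theta_B\oplus\operatorname{id}_W)\circ(\operatorname{id}_{TD\oplus\mathbb R^a}\oplus R)\big).$$
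Here $R=R_{\rho,0}$ for $\Theta$, and $R=R_{u,0}$ for $\Theta'$, because the gluing map takes the radial vector $u$ to $\xi$.

The map $R_{u,\pi/2}$ does not depend on $u$. So $R_{\rho,0}$ and $R_{u,0}$ are joined by the paths $R_{\rho,\theta}$ and $R_{u,\theta}$. These paths commute with $G_j$ whenever $u\in W^{G_j}$. We insert this admissible homotopy in the region $1\le|w|\le2$. With $f'=f$ on $M^\circ$, we obtain a structure $(f',\Theta')$ on $M'$.

*Step 4. Conditions 5.1.(1)–(3).* Put $S_j=S\cap W^{G_j}$. By Borel density, a ray in $W$ which is fixed by $\Gamma_j$ lies in $W^{G_j}$. Together with 2.3, formula 4.2.(1) and (5), this shows that the fixed set of $\Gamma_j$ in $M'$ is
$$D_j'=(D_j\cap M^\circ)\cup(Y_{l-j}\times B\times S_j).\tag{6}$$

Off the core, conditions (1) and (2) are inherited from $M$. On the core, (2) follows from 2.3 by projecting to $Y$. For (1), use an exponential chart on $Y$, together with the local parametrization
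$$(x,u,v)\mapsto\Big(\mathrm{Fl}_{\log|u+v|}(x),\ \frac{u+v}{|u+v|}\Big),\qquad x\in\hat B,\quad u\in S_j,\quad v\perp W^{G_j},$$
of $\hat B\times S$. In it $G_j$ acts by $(x,u,v)\mapsto(x,u,gv)$.

Condition (3) holds on $M^\circ$ by Step 3. For $g\in G_j$, the function $u\mapsto\log|gu|$ on $S$ vanishes along $S_j$, together with its differential. So along $Y\times B\times S_j$ the differential of $g$ on $\mathfrak g_l\oplus TB\oplus T_uS$ is $\operatorname{Ad}\oplus\operatorname{id}\oplus\,g$, and the fundamental field of $\alpha\in\mathfrak g_j$ is $(\alpha,0,0)$. Hence (3) holds on $Y\times B\times S$ as well.

*Step 5. Condition 5.1.(4).* The maps $f$ and $f'$ extend to the trace $N$ of 4.3, by $f_B$ on $Y\times B\times\mathbb D$. Put
$$N_j=D_j\cup\big(Y_{l-j}\times B\times(\mathbb D\cap W^{G_j})\big)\subset N .$$
By 4.3 and (6), the pairs $(N,M')$ and $(N_j,D_j')$ are $(k+1)$-connected. So it suffices to show that $H_i(\tilde N,\tilde N_j)=0$ for $i\le k$.

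Up to contractible factors, $(\tilde N,\tilde N_j)$ is the union of $(\tilde M,\tilde D_j)$ and $(Y_l,Y_{l-j})\times\tilde B$ along $(Y_l,Y_{l-j})\times\tilde D$. These three pairs have no homology in degrees at most $k$, by the hypothesis, by 2.4.(1) and by the Künneth formula. The Mayer-Vietoris sequence gives the claim. This proves assertion (1).

*Step 6. The fundamental group.* We have $\pi_1(B)=\pi$. By van Kampen's theorem, $\pi_1(M')=\pi_1(N)$ is the pushout of
$$\pi_1(M)\longleftarrow\Gamma_l\times\pi_1(D)\longrightarrow\Gamma_l\times\pi .$$

Suppose first that $M=Y_n$ and $f$ is constant. Then $\pi_1(D)$ maps trivially to $\pi$. Its image in $\pi_1(M)=\Gamma_n$ is $\Gamma_{n-l}$, which normally generates $\Gamma_n$ by 2.4.(2). So $\Gamma_n$ dies in the pushout, and $\Gamma_l$ dies with it. What remains is $\pi$.

Suppose next that $f$ identifies $\pi_1(M)$ with $\pi$. Then $\Gamma_l$ maps trivially to $\pi_1(M)$, since $f$ is constant on the orbits in $Z_l$. The two maps $\pi_1(D)\to\pi$ coincide, and they are onto because $\tilde D$ is connected by (4). Again the pushout is $\pi$. This proves assertion (2).

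*Step 7. The gain in connectivity.* By (4) and the hypothesis, $H_i(\tilde X,\tilde D)=0$ for $i\le c$. Since $f_B$ is $k$-connected and $c<k$, it follows that $H_i(\tilde B,\tilde D)=0$ for $i\le c$. Let $y_0\in Y$ be the base point. As $Y$ is connected, the Künneth formula gives
$$H_i\big((Y,y_0)\times(\tilde B,\tilde D)\big)=0\quad\text{for }i\le c+1.\tag{7}$$

Identify $B$ with $y_0\times B\times0\subset N$. Up to contractible factors, $(\tilde N,\tilde B)$ is the union of $(\tilde M,\tilde D)$ and $(Y,y_0)\times\tilde B$ along $(Y,y_0)\times\tilde D$. By (4), the first pair has no homology in degrees at most $k$. By (7), the map
$$H_i\big((Y,y_0)\times\tilde D\big)\to H_i\big((Y,y_0)\times\tilde B\big)$$
is surjective for $i\le c+1$ and injective for $i\le c$. The Mayer-Vietoris sequence therefore gives $H_i(\tilde N,\tilde B)=0$ for $i\le c+1$.

Since $f_B$ is $k$-connected, we get $H_i(\tilde X,\tilde N)=0$ for $i\le c+1$. By 4.3 the same holds with $M'$ in place of $N$. This proves assertion (3). ∎

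## 6. Realization of homotopy types

**6.1. Theorem.** *For all $m\ge1$ and $k\ge2$ there is $n>m$ with the following property. For every finite connected CW complex $X$ and every real vector bundle $E$ over $X$, there is a closed connected analytic manifold $M$ of dimension $2n(4n+1)$ with an analytic action of $Sp(m,m)$ such that:*

1. *The action is faithful and locally free, and it preserves a volume.*
2. *Some invariant open subset of full measure in $M$ is isomorphic, as an analytic $Sp(m,m)$-manifold with volume, to an invariant open subset of full measure in $Y_n$. Every noncompact closed subgroup is mixing on $M$.*
3. *There is a $k$-connected map $f:M\to X$ such that $TM$ is stably isomorphic to $f^*E$.*

*Proof.* Take $n$ as in 5.1 and start from $Y_n$. The homological hypothesis of 5.2 holds for it with $c=0$. Apply 5.2 at each of the $k$ levels, from the highest down to $m$, restricting the action to the next smaller group after each step.

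We arrive at a $G_m$-manifold $M$ with a structure $(f,\Theta)$, such that $f$ is bijective on $\pi_1$ and $H_i(\tilde X,\tilde M)=0$ for $i\le k$. By the relative Hurewicz theorem $f$ is $k$-connected, and $\Theta$ is the required stable isomorphism.

By 4.2 the action is locally free and preserves a volume. Each surgery replaces one closed invariant null set by another, which gives the isomorphism in (2). By the Howe-Moore theorem [20], every noncompact closed subgroup of $G_n$ is mixing on $Y_n$. Finally, the kernel of the action of $G_n$ on $Y_n$ is $\{\pm1\}$, which meets $G_m$ trivially. So the action on $M$ is faithful. ∎

The group $GL(m,\mathbb R)$ is a closed subgroup of $Sp(m,m)$, acting on a pair of complementary isotropic subspaces. So the theorem of the introduction follows by restriction.

**6.2. Corollary.** *Let $\mathfrak g$ be any finite dimensional real Lie algebra. For every finite connected complex $X$ and every $k$, there is a closed free $\mathfrak g$-manifold with invariant volume which has a $k$-connected map to $X$.*

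*Proof.* By Ado's theorem $\mathfrak g$ embeds in some $\mathfrak{gl}(m,\mathbb R)$. ∎

**6.3. Corollary.** *Let $G$ be a connected noncompact linear simple Lie group. For every $k$ there is a closed, $k$-connected, stably parallelizable analytic manifold on which $G$ acts faithfully, analytically and locally freely, preserving a volume, and such that every noncompact closed subgroup is mixing. In particular [6, Conjecture 1.4] fails for each such group of real rank at least two.*

*Proof.* Such a group is closed in some $GL(m,\mathbb R)$. Apply 6.1 with $X$ a point, and with $k+1$ in place of $k$. ∎

**6.4. Remarks.** For fixed $m$ and $k$, all the actions in 6.1 are measurably isomorphic to one homogeneous action. So the measurable dynamics determines nothing about the homotopy type below degree $k$. By Gromov's theorem, the actions in 6.3 with $k\ge1$ preserve no analytic rigid geometric structure.

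The restriction to a finite range of degrees cannot be dropped. The group $Sp(m,m)$ contains a two dimensional torus, and such a torus cannot act locally freely on a rational homology sphere. We have made no attempt to keep the dimension small. We do not know whether the manifolds in 6.3 can be chosen to admit a principal connection in the sense of [1, 3.1].
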